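\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{On the determination of lattices by Siegel theta series of sublinear degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for large $n$, every lattice in $\R^n$ is determined up to isometry by its Siegel theta series of degree $\lceil n^{1-c}\rceil$. No integrality assumption is made. This improves Kitaoka's degree $n-1$ by a power of $n$.
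\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $L$ be a lattice in the Euclidean space $V=\R^n$. Its Siegel theta series of degree $g$ is
\[
\vartheta^{(g)}_L(Z)=\sum_{X\in L^g}\exp\bigl(\pi i\tr(X^tXZ)\bigr).
\]
The coefficients count the $g$-tuples in $L$ with a given Gram matrix. Let $g(n)$ be the least $g$ for which this series determines every lattice in $\R^n$ up to isometry. Trivially $g(n)\le n$. In this paper, we study the growth of $g(n)$.

Degree one is the isospectral problem for flat tori. Schiemann \cite{Sch90,Sch97} proved $g(3)=1$ and $g(4)>1$. The two even unimodular lattices of rank $16$ have the same series in degree three \cite{Igu67,Kne67}. In the other direction, Kitaoka \cite{Kit76} separated classes of integral lattices in degree $n-1$. See \cite[\S6]{NRR} for the problem in terms of the $k$-spectrum of a lattice. We know of no published sublinear bound, even for even unimodular lattices.

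Our main theorem (Theorem \ref{main}) says that
\[
g(n)=O(n^{1-c})\qquad\text{for an absolute constant }c>0 .
\]
The constant given by the proof is small, and we do not determine the true order of $g(n)$. The proof has three parts.
\begin{itemize}
\item By a doubling identity, two lattices with the same theta series have the same \emph{span} of theta series with characteristics in a smaller degree. Leading terms of the latter series are Gram matrices of solutions of closest vector problems. A dimension count reduces the theorem to showing that such a Gram matrix usually determines the lattice and the characteristic.
\item Once a few coordinates of the characteristic, the \emph{seeds}, are known, each further coordinate is identified by a few closest vector problems.
\item Two candidates for the seeds give rise to an endomorphism of $L$ whose adjoint also preserves $L$. Such endomorphisms form an integral lattice, whether or not $L$ is integral. Counting points in that lattice leaves few candidates.
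\end{itemize}

The doubling identity is an elementary form of the factorization of theta kernels behind the doubling method \cite{GPSR87}. Rigidifying a lattice by a random auxiliary vector is an idea of Haviv and Regev \cite{HR14}. We also use the linearity test of Blum, Luby and Rubinfeld \cite{BLR93}, and a variant of the conditioning argument of Montanari \cite{Mon08} and Raghavendra and Tan \cite{RT12}. The results needed from convex geometry are stated in Sect.~\ref{quoted}.

\section{Settings and notations}

Throughout, $n$ is large and all estimates are uniform in the lattices. We write $C,c$ for positive absolute constants, and $\gamma$ for a quantity of size $n^{O(\log n)}$; these may change at each occurrence. We fix a sufficiently small absolute $\delta>0$. The constants implied in $n^{O(\delta)}$ do not depend on $\delta$. Put
\[
\Gamma=\exp(\log^3n),\qquad P=\lceil\Gamma^{20}\rceil,
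\]
and fix a prime $p\in[\Gamma,2\Gamma]$. The operator and Hilbert--Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_2$. The distance between probability laws is total variation.

\subsection{Quoted results}\label{quoted}

Let $X$ be uniform in a symmetric convex body $K\subset\R^n$, with identity covariance. Let $B$ be the unit ball, let $N(\cdot,\cdot)$ denote covering numbers, and let $Z_h$ be the body with support function $(\E|\ip X\theta|^h)^{1/h}$.
\begin{itemize}
\item[(C1)] $K\subset(n+1)B$, and $(\E f(X)^d)^{1/d}\le Cd\,\E f(X)$ for every seminorm $f$ and $d\geq1$ (see \cite{BGVV14}).
\item[(C2)] For an orthogonal projection $\pi$ of rank $w$, we have $\bP\bigl(\bigl||\pi X|-\sqrt w\bigr|\ge\sqrt w/10\bigr)\le Ce^{-c\sqrt w}$ \cite[Theorem 1.1]{GM11}.
\item[(C3)] For $1\le h\le n$ and $\rho>0$,
\[
\log N(Z_h,\rho B)\le Cnh\rho^{-2}\log^4n,\qquad \log N(\rho B,K)\le C\rho^2\log^2n .
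\]
\end{itemize}
The first bound in (C3) is Sudakov's inequality with $M^*(Z_h)\le C\sqrt h\log^2n$ \cite[Theorem 1.2]{Mil15}. The second is the dual Sudakov inequality with the recent bound $M(K)\le C\log n/\sqrt n$ of Bizeul and Klartag \cite{BK25}; see also \cite[Theorem 2.1]{BP26}.

We use standard facts on entropy. The most likely value of a random variable fails with probability at most its entropy. If the relative entropy of $\bP$ with respect to $\bP'$ is at most $\eta$, then their distance is at most $\sqrt\eta$, and
\begin{equation}\label{KL}
\bP'(E)\le2\bP(E)+2\eta,\qquad \bP(E)\log(1/\bP'(E))\le\eta+\log2
\end{equation}
for every event $E$.

A random vector $G$ is \emph{subgaussian} if $\E e^{\ip G\theta}\le e^{|\theta|^2/2}$ for all $\theta$. Then $\E|AG|^4\le C\|A\|_2^4$ for every matrix $A$. A $d\times j$ matrix with independent subgaussian columns has norm at most $C\sqrt{d+j}$ with probability at least $1-e^{-d-j}$.

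\subsection{Voronoi cells}

Let $K_\Lambda$ be the closed Voronoi cell of a lattice $\Lambda$. For $t\in V/\Lambda$, fix a shortest representative $r(t)\in K_\Lambda$. We call $t$ a \emph{tie} if it has more than one. We write $L^*$ for the dual lattice, $K=K_L$ and $K^*=K_{L^*}$.

Fix a Korkine--Zolotarev basis of $L$, with Gram--Schmidt vectors $\lambda_ie_i$, where $|e_i|=1$ and $\lambda_i>0$. By \cite{LLS90}, we have $\lambda_j\le\gamma\lambda_i$ for $j\le i$. Coordinates always refer to $(e_i)$.

\begin{lem}\label{box}
Put $\mathcal B=\{v:|v_i|\le\lambda_i\}$ and $\mathcal B^*=\{v:|v_i|\le\lambda_i^{-1}\}$. Then $\gamma^{-1}\mathcal B\subset K\subset\gamma\mathcal B$ and $\gamma^{-1}\mathcal B^*\subset K^*\subset\gamma\mathcal B^*$.
\end{lem}

\begin{proof}
The projection of $K$ to the span of $e_1,\dots,e_i$ lies in the Voronoi cell of the corresponding sublattice, whose radius is at most $\gamma\lambda_i$. If the last nonzero coordinate of $z\in L$ has index $i$, then $|z|\ge\lambda_i$, so $|\ip vz|\le\gamma|z|^2$ for $v\in\mathcal B$. For $L^*$, use the reversed dual basis.
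\end{proof}

For an integer $q\ge\Gamma$, let $\mu_{\Lambda,q}$ be the law of $q\,r(t)\in\Lambda$ for $t$ uniform in $q^{-1}\Lambda/\Lambda$. The facet vectors of $K_\Lambda$ span $V$ and lie in $2K_\Lambda$, so $\Lambda$ has a basis in $nK_\Lambda$. We call such a basis \emph{short}.

\begin{lem}\label{vor}
\begin{enumerate}
\item Let $t$ be uniform in a coset of $q^{-1}\Lambda/\Lambda$. The sum of $r(t)$ and an independent uniform vector in $K_\Lambda/q$ lies in $(1+1/q)K_\Lambda$ and has density at most $1/\vol K_\Lambda$. The probability of a tie is $O(n/q)$.
\item Translation by $d\in\Lambda\cap uK_\Lambda$, where $u\ge1$, moves $\mu_{\Lambda,q}$ by $O(nu/q)$.
\item Under these laws, a nonzero homomorphism, real quadratic form, or real bilinear form in independent arguments vanishes with probability at most $3/4+o(1)$.
\item If a linear form has absolute value at most $b$ with $\mu_{\Lambda,q}$-probability at least $2/3$, then it is bounded by $5n^2b/q$ on $K_\Lambda$.
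\end{enumerate}
\end{lem}

\begin{proof}
The cells $r(t)+K_\Lambda/q$ have disjoint interiors. This gives (1), and shows that $q\,r(t)$ is interior to $(q-u)K_\Lambda$ with probability $1-O(nu/q)$, which gives (2). For (3), take first or second differences along a short basis. In (4), part (2) bounds the form by $2b$ on $\Lambda\cap(q/n^2)K_\Lambda$. Every point of $(q/2n^2)K_\Lambda$ differs from a point of that set by an element of $K_\Lambda$, and the bound follows.
\end{proof}

\begin{lem}\label{blr}
Let $f$ map $\Lambda$ to an abelian group, and let $u,u'\sim\mu_{\Lambda,P^2}$ be independent. Suppose that $f(u+u')\ne f(u)+f(u')$ with probability $\eta\le1/100$. Then there is a homomorphism $\varphi$ such that, for each $d\in\Lambda\cap PK_\Lambda$,
\[
\bP\bigl(f(u+d)-f(u)\ne\varphi(d)\bigr)\le2\eta+\Gamma^{-1}.
\]
\end{lem}

\begin{proof}
Let $d\in\Lambda\cap\Gamma PK_\Lambda$. By Lemma \ref{vor}(2),
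\[
f(u+d)+f(u')=f(u+u'+d)=f(u)+f(u'+d)
\]
outside probability $2\eta+\Gamma^{-1}$. So $f(u+d)-f(u)$ takes a single value $\varphi_0(d)$ outside that probability. It follows that $\varphi_0(d+d')=\varphi_0(d)+\varphi_0(d')$ whenever all three are defined. Let $\varphi$ agree with $\varphi_0$ on a short basis. By rounding the coordinates along a segment, any $d\in\Lambda\cap PK_\Lambda$ is joined to $0$ by basis steps inside $(P+n^2)K_\Lambda$. Hence $\varphi(d)=\varphi_0(d)$.
\end{proof}

\subsection{Gaussian weights}

\begin{lem}\label{gauss}
Let $s>0$, and choose $t\in P^{-1}L/L$ with probability proportional to $\exp(-|r(t)|^2/2s^2)$. One can couple $t$ with a subgaussian vector $G$ so that, with probability at least $1-\Gamma^{-1}$, the point $t$ is not a tie and $|r(t)/s-G|\le\Gamma^{-1}$. Moreover, there is a subspace $W$, containing all $e_i$ with $s\Gamma^2\le\lambda_i\le s\Gamma^6$, such that the components of $G$ in $W$ and $W^\perp$ are independent and the former is standard Gaussian.
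\end{lem}

\begin{proof}
Scale so that $s=1$. Let $U$ and $U'$ be spanned by the vectors of $L$ of length at most $\Gamma$ and $\Gamma^7$ respectively. Put $W=U'\cap U^\perp$ and $L_0=L\cap U$. Since $\lambda_j\le\gamma\lambda_i$ for $j\le i$, the space $W$ contains the stated vectors. Let $\pi$ be the projection onto $U^\perp$.

Choose a point of $P^{-1}L/L_0$ with weight $\exp(-\operatorname{dist}(x,L_0)^2/2)$, and add a uniform vector in $K_{L_0}/P$. The radius of $K_{L_0}$ is at most $n\Gamma$. So, up to distance $O(n^2\Gamma^2/P)$, the result consists of a Gaussian $G_1$ on $U$ conditioned to $K_{L_0}$ and an independent discrete Gaussian on $\pi(L)/P$. Both are subgaussian, by Anderson's inequality and Poisson summation respectively.

Add next a uniform vector in the Voronoi cell of $\pi(L\cap U')/P\subset W$. On the ball of radius $\Gamma$, this changes the Gaussian weight by a factor $1+O(n\Gamma^8/P)$. Thus, up to distance $\Gamma^{-3}$, we obtain $G=G_1+G_2+G_3$ with independent terms, where $G_2$ is standard Gaussian on $W$ and $G_3$ is a centered discrete Gaussian in $U'^\perp$.

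With probability $1-O(n/P)$, we have $G_1\in(1-2/P)K_{L_0}$ and $|G|\le\Gamma/4$. Removing the two added vectors then gives a representative $x$ with $|x|<\Gamma/2$ whose $U$-component is interior to $K_{L_0}$. Such an $x$ is the unique shortest vector of $x+L$. Finally, $r$ embeds $P^{-1}L/L$ in $P^{-1}L/L_0$ preserving weights, and we have shown that the image has probability at least $1-\Gamma^{-2}$.
\end{proof}

\subsection{Integral endomorphisms}

Put $\cO=\{\Phi:\Phi L\subset L,\ \Phi^tL\subset L\}$. Its elements also preserve $L^*$. The form $\tr(\Phi^t\Psi)$ makes $\cO$, and each matrix ring over it, a positive definite integral lattice. The following polynomial argument is standard (cf.\ \cite{DGS77,RSD23}).

\begin{lem}\label{count}
An integral lattice of rank at most $n^3$ has at most $n^{CT}$ vectors of squared length at most $T$, for $T\ge1$.
\end{lem}

\begin{proof}
For each $v$ of squared length $j$, the polynomial $\prod_{i=-j}^{j-1}(\ip xv-i)$ vanishes at all other vectors of that length, but not at $v$. These polynomials are independent and have degree $2j$.
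\end{proof}

Let $\phi\in\Aut L$ and $j=\rk(\phi-1)$. Then $\|\phi-1\|_2^2\le4j$. The order of $\phi$ is prime to $p$, so $\phi$ fixes a fraction $p^{-j}$ of $p^{-1}L/L$. By Lemma \ref{count},
\begin{equation}\label{stab}
\text{the mean order of the stabilizer of a point of $p^{-1}L/L$ is }1+o(1).
\end{equation}

\section{The doubling argument}

A \emph{program} is a finite list of sources followed by a finite list of steps. Its \emph{length} is their total number.
\begin{itemize}
\item A source specifies one of the symbols $\Lambda_i\in\{L,L^*\}$, a modulus $q_i$, and a width $s_i\in(0,\infty]$. It takes a value $t_i\in q_i^{-1}\Lambda_i/\Lambda_i$ and produces $r(t_i)$.
\item A step forms a prescribed real linear combination of the vectors produced so far, its \emph{target}. It produces a vector closest to the target in a prescribed one of $L,L^*$.
\end{itemize}
The same program can be run on any lattice $L$. An \emph{input} $t=(t_i)$ has weight $\prod_i\exp(-|r(t_i)|^2/2s_i^2)$, and random inputs are drawn in proportion to their weight. An input is \emph{regular} if no tie occurs. Its \emph{output} is then the Gram matrix of all vectors produced.

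\begin{prop}\label{doubling}
Consider a program of length at most $g/3$ having a source on $L$ of modulus $p$ and infinite width. For $i=1,2$, let $\Omega_i$ be a set of regular inputs for $L_i$ of probability at least $3/4$. Suppose that any two elements of $\Omega_1\sqcup\Omega_2$ with the same output belong to the same $\Omega_i$ and the same $\Aut L_i$-orbit. Then $\vartheta^{(g)}_{L_1}\ne\vartheta^{(g)}_{L_2}$.
\end{prop}

\begin{proof}
Suppose that the series agree. Then the covolumes agree. A partial Fourier transform of an $O(V)$-invariant Schwartz function on $V^g$ is invariant, hence a function of the Gram matrix. By Poisson summation, the number of tuples in $L_i^a\times(L_i^*)^b$ with a given Gram matrix is independent of $i$ whenever $a+b\le g$.

For an input $t$, let $\vartheta_t(T)$ count the tuples with Gram matrix $T$ that consist of an arbitrary representative of each $t_i$ and an arbitrary vector of the prescribed lattice for each step. Fix radii $\rho=(\rho_i)$. Let $m_\rho(t)$ be the number of representatives $(x_i)$ of $t$ with $|x_i|\le\rho_i$ for all $i$. The doubled sum
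\[
\sum_t m_\rho(t)\,\vartheta_t(T)\,\vartheta_t(T')
\]
counts tuples of at most $g$ vectors of $L$ and $L^*$ subject to conditions on their Gram matrix. Indeed, use as variables the vectors $q_ix_i$, the differences between $x_i$ and the other two representatives, and the step vectors. So the sum is the same for $L_1$ and $L_2$.

Consequently a finitely supported function of $T$ annihilates all $\vartheta_t$ with $m_\rho(t)>0$ for one lattice if and only if it does so for the other. The two families therefore have the same span. Its dimension is at most the number of orbits of such inputs, for either lattice.

Attach to $T$ the list of squared lengths of the representatives, followed by the squared distances from the step vectors to their targets. For regular $t$, the lexicographic minimum of this list on the support of $\vartheta_t$ is attained only at the output of $t$. Hence series $\vartheta_t$ with distinct outputs are linearly independent. So the number of orbits with $m_\rho>0$ meeting $\Omega_1\sqcup\Omega_2$ is at most the total number of orbits with $m_\rho>0$ for either lattice.

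The weight is a positive mixture of the indicators of $m_\rho>0$, with the same mixing measure for both lattices. The inequality therefore holds for weighted numbers of orbits. Let $Z_i$ be the total weight of inputs for $L_i$, divided by $\#\Aut L_i$. Using \eqref{stab}, we get
\[
\tfrac34(Z_1+Z_2)\le(1+o(1))\min(Z_1,Z_2),
\]
which is impossible.
\end{proof}

\section{Statement of the main theorem}

\subsection{Definition of the program}\label{program}

Fix non-isometric lattices $L_1,L_2$ of equal covolume, and let $L$ be either of them. Our program depends on independent random parameters $a_l$, $s$, $S$, whose law is the same for both lattices. Put
\[
k=\lceil n^{1-\delta}\rceil,\quad D=\lceil8n^\delta\rceil,\quad J=D^3+\lceil10n^{3\delta}\rceil,\quad \iota_0=\lceil\log_2(4P^2)\rceil,\quad \Lambda^\circ=\Lambda\cap3P^2K_\Lambda .
\]

\subsubsection*{Seeds and addresses}
For each $\Lambda\in\{L,L^*\}$, take sources $t_1,\dots,t_{2D}$ and $t'_1,\dots,t'_J$ of modulus $p$ and infinite width. These are the \emph{seeds}, and the vectors $p\,r(t_i)$, $p\,r(t'_j)$ are the \emph{seed vectors}. For uniform $a_1,\dots,a_k\in(\Z/p)^{2D}$, put $f_l=r(\sum_ia_{li}t_i)$. The \emph{address} of $x\in\Lambda^\circ$ consists of $|x|^2$, its inner products with the seed vectors of $L$ and $L^*$, and the numbers
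\[
\ip{r(2^{-\iota}x+t'_j)}{f_l}\qquad(1\le\iota\le\iota_0,\ j\le J,\ l\le k).
\]

\subsubsection*{Windows}
For $\alpha\in\Z$, the \emph{window} $I_\alpha$ is $\{i:\Gamma^\alpha\le\lambda_i<\Gamma^{\alpha+2}\}$. It is \emph{heavy} if $\#I_\alpha\ge n^{0.995}$. Let $\Sigma$ consist of $1$ and the numbers $\Gamma^{\alpha-3}$ for which $I_\alpha$ is heavy for $L_1$ or $L_2$. Then $\#\Sigma\le5n^{0.005}$.

\subsubsection*{Multipliers}
There are finitely many sums of three inner products of vectors in $L_1^\circ$, or in $L_2^\circ$. Choose a finite set $\mathcal S\subset\R$ such that, for each nonzero such sum $\theta$,
\begin{equation}\label{mult}
\operatorname{dist}(S\theta,\Z)\le1/10\quad\text{for at most half of the }S\in\mathcal S .
\end{equation}
A fine grid in a long interval has this property. For $d\in L$, let $\psi_S(d)$ be the vector of $L^*$ closest to $Sd+r(t'_1)$, where $t_1'$ is the seed of $L^*$ and ties are broken by $r$. Thus $\psi_S(d)-Sd\in2K^*$.

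\subsubsection*{Blocks}
A \emph{block} has uniform parameters $s\in\Sigma$ and $S\in\mathcal S$, and eight sources giving independent vectors
\[
x_0\sim\mu_{L,p},\quad x\sim\mu_{L,P},\quad u,u'\sim\mu_{L,P^2},\quad y\sim\mu_{L^*,P},\quad v,v'\sim\mu_{L^*,P^2},\quad z=P\,r(t).
\]
Here $t$ is a source on $L$ of modulus $P$ and width $s$. Put
\[
c_1=\psi_S(u+u')-\psi_S(u)-\psi_S(u'),\qquad c_2=\psi_S(u+x)-\psi_S(u)-\psi_S(x).
\]
Both lie in $L^*\cap6K^*$. The \emph{slots} of the block are of three kinds:
\begin{enumerate}
\item[(i)] $x_0,x,z,u,u',u+u'$, and $u+d$ for $d=x_0,x,z$ or a seed vector of $L$;
\item[(ii)] $y,v,v',v+v'$, and $v+d$ for $d=y,c_1,c_2$ or a seed vector of $L^*$;
\item[(iii)] $\psi_S(d)$ for $d=x,u,u',u+u',u+x$.
\end{enumerate}
Their number is $M=n^{O(\delta)}$.

The program consists of the seeds, $N=\lfloor k/(M\iota_0J)\rfloor=n^{1-O(\delta)}$ blocks, and the steps needed for the $f_l$, for the slots, and for the addresses of the slots of kinds (i) and (ii). Its length is $O(k)$. Its output determines these addresses and all inner products of slots.

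\subsection{Main theorem}

\begin{thm}[Main]\label{main}
There are absolute constants $c>0$ and $n_0$ with the following property. If $n\ge n_0$, $g\ge n^{1-c}$, and $L_1,L_2\subset\R^n$ are lattices with $\vartheta^{(g)}_{L_1}=\vartheta^{(g)}_{L_2}$, then $L_1$ and $L_2$ are isometric.
\end{thm}

Sorting tuples by the sublattice they generate gives the following.

\begin{cor}
For $n\ge n_0$, a lattice in $\R^n$ is determined up to isometry by the multiset of isometry classes of its sublattices of rank at most $\lceil n^{1-c}\rceil$.
\end{cor}

\section{Proof of the main theorem}

We check the hypothesis of Proposition \ref{doubling} for the program of Sect.~\ref{program}. One counting statement, Proposition \ref{list}, is postponed to Sect.~\ref{lists}.

\subsection{Uniqueness of addresses}

In this subsection, $\Lambda$ is $L$ or $L^*$, and $K$ stands for $K_\Lambda$.

\begin{lem}\label{frame}
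With probability at least $1-n^{-20}$ over the seeds, the following holds for all subspaces $Z\ne0$. The probability over $a_1$ that $f_1\perp Z$ is at most $1-c$, and it is at most $2^{-D}$ if $\dim Z\ge D^3$.
\end{lem}

\begin{proof}
The condition $f_1\perp Z$ puts $f_1$ in a subspace of codimension $\dim Z$. So we may use the Euclidean structure in which the uniform vector $X$ of $K$ has identity covariance.

For linearly independent $a,a'$, the points $\sum a_it_i$ and $\sum a_i't_i$ are independent and uniform. Let $t$ be uniform in $p^{-1}\Lambda/\Lambda$. By (C1), for $d\le4D$,
\[
\E_{\rm seeds}\bigl|\E_{a_1}f_1^{\otimes d}-\E\,r(t)^{\otimes d}\bigr|^2\le8p^{1-2D}(n+1)^{8D}.
\]
With the stated probability, all these differences have norm at most $n^{-D}$. Fix such seeds.

By Lemma \ref{vor}(1) and (C1), every unit linear form in $f_1$ has second moment $1+o(1)$ and fourth moment at most $C$. The Cauchy--Schwarz inequality gives the first assertion.

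Let $\pi$ be an orthogonal projection of rank $w=D^3$, and put $F(\xi)=(1-|\pi\xi|^2/w)^{2D}$. By Lemma \ref{vor}(1), the vector $r(t)$ is within $n^{-5}$ of a vector whose density is at most twice that of $X$. Split according to the event in (C2), and use (C1) and Cauchy--Schwarz on that event. This gives
\[
\E F(r(t))\le2\cdot16^{-D}+(CD)^{4D}e^{-cD^{3/2}} .
\]
Also $|\E F(f_1)-\E F(r(t))|\le4^Dn^{-D}$. Since $F\geq 0$, and $F=1$ on $\ker\pi$, we get $\bP(\pi f_1=0)\le2^{-D}$.
\end{proof}

\begin{prop}\label{address}
Fix $x\in\Lambda^\circ$. With probability at least $1-n^{-10}$ over the seeds and the $a_l$, no other vector of $\Lambda^\circ$ has the address of $x$.
\end{prop}

\begin{proof}
If $x'\ne x$ lies in $\Lambda^\circ$, then $2^{-\iota}(x'-x)$ represents a nonzero $d\in\frac12\Lambda/\Lambda$ for some $\iota\le\iota_0$. If the addresses agree, all $f_l$ are orthogonal to the nonzero vectors
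\[
z_j=r(2^{-\iota}x+t_j'+d)-r(2^{-\iota}x+t'_j)\in\tfrac12\Lambda\cap2K\qquad(j\le J).
\]
We take a union bound over $(\iota,d)$. For each pair, the $z_j$ are independent of each other and of the $f_l$. Assume the conclusion of Lemma \ref{frame}.

Put $h=n^{1-3\delta}$ and $K'=(1+1/p)K$. Call $d$ \emph{exceptional} if it has a representative $z$ with $\vol(K'\cap(K'-z))\ge e^{-h}\vol K'$. For such $z$ and any $\theta$, a uniform vector $X$ of $K'$ satisfies $|\ip X\theta|\ge|\ip z\theta|/2$ with probability at least $e^{-h}/2$. So $z\in11Z_h$, where $Z_h$ is attached to $K'$. A translate of $K'/8$ contains at most one point of $\frac12\Lambda$. By (C3) with $\rho^2=\sqrt{nh}$, there are at most $\exp(Cn^{1-3\delta/2}\log^4n)$ exceptional classes. Each contributes probability at most $(1-c)^k$, so their total is negligible.

If $d$ is not exceptional, every atom of $z_j$ has mass at most $2e^{-h}$, by Lemma \ref{vor}(1). A subspace $Z$ contains at most $5^{\dim Z}$ points of $\frac12\Lambda\cap2K$, by packing translates of $\frac12(K\cap Z)$. So $\bP(z_j\in Z)\le e^{-h/2}$ if $\dim Z<D^3$. The probability that the $z_j$ span fewer than $D^3$ dimensions is therefore at most $2^Je^{-h(J-D^3)/2}\le2^Je^{-5n}$. Otherwise, all $f_l$ are orthogonal to them with probability at most $2^{-Dk}\le2^{-8n}$. There are fewer than $\iota_02^n$ pairs $(\iota,d)$, and the proposition follows.
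\end{proof}

\subsection{States and data}

Choose a representative of each $\Aut L$-orbit of seed tuples, and call these representatives \emph{states}. Apply to the input an automorphism, depending only on the seeds, that takes the seeds to a state $\sigma$. The blocks keep their law and are independent of $\sigma$. The output of a regular input is unchanged.

The \emph{label} of a slot $\omega$ of kind (i) or (ii) is its kind and its address. We \emph{enlarge} the label by adding $\omega$ itself in two cases: if a tie occurs among the points $2^{-\iota}\omega+t_j'$, or if another vector of $\Lambda^\circ$ without such ties has the same address. The label of $\psi_S(d)$ is its kind, $S$, and the label of $d$. Given $\sigma$ and the $a_l$, a label always determines its vector.

With probability $1-o(1)$, the input is regular and no label is enlarged. Indeed, this event is invariant under $\Aut L$, so we may compute with uniform seeds. Each slot of kind (i) or (ii) is independent of the seeds, up to distance $\Gamma^{-1}$ for the slots $u+d$ and $v+d$. So are the arguments of $\psi_S$. Now apply Lemmas \ref{vor}(1) and \ref{gauss} and Proposition \ref{address}.

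Let $\cD_\kappa$ consist of the $a_l$, the parameters and labels of the first $\kappa$ blocks, and the inner products of slots from distinct blocks among them.

\begin{prop}\label{list}
For each lattice $L=L_i$, there is a set of states $\cL_i$, depending only on $\cD_{\lfloor N/2\rfloor}$, such that $\#\cL_i\le\exp(n^{0.995+O(\delta)})$ and $\sigma\in\cL_i$ with probability $1-o(1)$.
\end{prop}

\subsection{Conclusion of the proof}

Let $\sigma$ be a state of $L$, and let $\sigma'$ be a different state, belonging to a lattice $L'\in\{L_1,L_2\}$. Call a block \emph{compatible} with $\sigma'$ if its labels under $\sigma$ are the labels of some block under $\sigma'$. We claim that this has probability at most $1-c$, for any fixed $a_l$.

Suppose not. Let $f(x)\in L'$ be the vector whose label under $\sigma'$ is the label of $x$ under $\sigma$, and put $f(x)=0$ if there is none. For a compatible block,
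\[
f(u+u')=f(u)+f(u'),\quad f(u+x)=f(u)+f(x),\quad |f(x)|=|x|,\quad \ip{f(x)}{d'}=\ip xd
\]
for corresponding seed vectors $d,d'$. By Lemma \ref{blr}, $f(x)$ agrees with a homomorphism $\varphi(x)$ with probability at least $0.9$. By Lemma \ref{vor}(3), $\varphi$ is isometric and $\varphi(d)=d'$. It maps $L$ onto $L'$, since the covolumes agree. So $L=L'$ and $\sigma=\sigma'$, a contradiction.

Apply both list constructions of Proposition \ref{list} to the data, using the empty list for impossible data. The remaining blocks are independent of the lists, and $N=n^{1-O(\delta)}$. Hence, with probability $1-o(1)$, the true state is the only member of $\cL_1\sqcup\cL_2$ compatible with all blocks.

Let $\Omega_i$ be the set of regular inputs for $L_i$ for which this holds and no label is enlarged. We can fix the parameters so that both $\Omega_i$ have probability at least $3/4$. On $\Omega_1\sqcup\Omega_2$, the output determines the data. The data determine the lattice and the state, and then the labels determine all the sources. Proposition \ref{doubling} gives $\vartheta_{L_1}^{(g)}\ne\vartheta_{L_2}^{(g)}$ for $g\ge Cn^{1-\delta}$. Lattices of different covolume are separated in degree one. This proves Theorem \ref{main}, with $c=\delta/2$, once Proposition \ref{list} is established.

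\section{The list of states}\label{lists}

We now prove Proposition \ref{list}. Fix $L=L_i$, and extend the sequence of blocks indefinitely. The entropy of the state satisfies $H(\sigma)\le n^{1+O(\delta)}$.

\subsection{Conditioning}

Given $\kappa$, the \emph{type} $\tau_\sigma(\omega)$ of a later slot is its label together with its inner products with all slots of the first $\kappa$ blocks. Once $\cD_\kappa$ and $\sigma$ are given, this is defined for every possible value of the slot. The type $\tau_\sigma(\beta)$ of a later block consists of its parameters and the types of its slots. Let $T_j$ be the relative entropy, given $\cD_\kappa$, of the joint law of the types of $j$ later blocks with respect to the product of their marginals. Put $j_0=\lceil n^{0.49}\rceil$.

\begin{lem}\label{plateau}
There are $\kappa\le N/2$, $1\le h\le n^{O(\delta)}$ and $\varepsilon=n^{-1+O(\delta)}$ such that, with probability $1-o(1)$, the following hold conditionally on $\cD_\kappa$.
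\begin{enumerate}
\item The mutual information of $\sigma$ and $\tau_\sigma(\beta)$ is at most $h$.
\item $T_2\le\varepsilon$ and $T_{2j_0}\le j_0^2\varepsilon$.
\item There is a symmetric function $F$ such that, for two later blocks and with probability at least $1-\varepsilon$, we have $F(\tau_\sigma(\omega),\tau_\sigma(\omega'))=\ip\omega{\omega'}$ for all slots $\omega$ of the first and $\omega'$ of the second. Each value of $F$ is $0$ or an inner product of possible slots of the given kinds.
\end{enumerate}
\end{lem}

\begin{proof}
Put $h_\kappa=H(\cD_{\kappa+1}\mid\cD_\kappa)-H(\beta)$, where $\beta$ is one block. Given $\sigma$ and $\cD_\kappa$, a block and its type determine each other. So $h_\kappa\geq0$ is the mean of the information in (1). Since $H(\cD_\kappa\mid\cD_0)\le H(\sigma)+\kappa H(\beta)$, we have $\sum_\kappa h_\kappa\le H(\sigma)$.

Choose a uniform slot from each of the first $\kappa+2$ blocks. Divide these slots into two groups of size at least $\kappa/2$, with the last two in different groups. Given $\cD_0$ and the labels, the array of inner products between the groups is a function of $\sigma$. By exchangeability and the chain rule, each entry has entropy at most $4H(\sigma)/\kappa^2$ given $\cD_0$, the labels and the other entries.

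The choices of the earlier slots are independent of everything else. So the same bound holds for the inner product of the last two slots, given $\cD_\kappa$ and their types. Let $F$ be its most likely value, taking the least one in a tie and $0$ on impossible pairs. The mean failure probability in (3) is at most $4M^2H(\sigma)/\kappa^2$.

The data $\cD_{\kappa+j}$ consist of $\cD_\kappa$, the $j$ new types, and the inner products between the new blocks. Therefore
\[
\E T_j\le\sum_{i<j}(h_\kappa-h_{\kappa+i})+4j^2M^2H(\sigma)/\kappa^2 .
\]
Average over $\kappa$ with a probability weight supported in $[N/4,N/2]$ whose values are $O(1/N)$ and whose successive differences are $O(1/N^2)$. The average of $h_\kappa$ is $O(H(\sigma)/N)$, and that of $h_\kappa-h_{\kappa+i}$ is $O(iH(\sigma)/N^2)$. Markov's inequality, with a loss of $n^\delta$, finishes the proof.
\end{proof}

Fix such a value of $\cD_\kappa$. From now on, states are drawn independently from the conditional law of $\sigma$. The types of two blocks with independent states have exactly the product law. By \eqref{KL}, a statement about two block types that fails with probability $\eta$ for a common state fails with probability $O(\eta+\varepsilon)$ for independent states.

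\subsection{The endomorphism attached to two states}

For a slot type $\tau$ and a state $\sigma'$, apply Lemma \ref{blr} to $d\mapsto F(\tau,\tau_{\sigma'}(d))$ on $L^\circ$, extended by zero. Write the resulting homomorphism as $\ip{\xi_{\sigma'}(\tau)}\cdot$. Put $\xi_{\sigma'}(\tau)=0$ if the hypothesis of that lemma fails. Define $\xi^*_{\sigma'}(\tau)$ in the same way, using $L^*$.

\begin{prop}\label{Phi}
With probability $1-O(\varepsilon)$, a pair of states has a map $\Phi_{\sigma\sigma'}\in\cO$ which takes the seed vectors of $\sigma$ to those of $\sigma'$ and satisfies
\[
\Phi_{\sigma\sigma'}^t=\Phi_{\sigma'\sigma},\qquad\Phi_{\sigma\sigma'}K\subset\gamma K .
\]
If $d,d'$ are slots $x$ or $z$ of independent blocks, then with overall probability $1-O(\varepsilon)$,
\[
\xi_{\sigma'}(\tau_\sigma(d))=\Phi_{\sigma\sigma'}d,\qquad F(\tau_\sigma(d),\tau_{\sigma'}(d'))=\ip{\Phi_{\sigma\sigma'}d}{d'}.
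\]
\end{prop}

\begin{proof}
Take blocks $\beta,\beta'$ with states $\sigma,\sigma'$. We write slots for their types, with left arguments from $\beta$ and right arguments from $\beta'$. Consider these statements and their counterparts with the blocks exchanged:
\begin{itemize}
\item[(a)] In each argument, $F$ respects the additive relations between the slots, including $\psi_S(u+u')-\psi_S(u)-\psi_S(u')=(v+c_1)-v$ and its analogue for $c_2$.
\item[(b)] For each seed vector $d$ of $L$, the difference $F(x_0,u+d)-F(x_0,u)$ equals the corresponding entry in the address of $x_0$. The same holds for $L^*$, with $v$ in place of $u$.
\item[(c)] $|F(x_0,y)|\le\gamma pP$ and $|F(x_0,\psi_S(x))-SF(x_0,x)|\le\gamma p$.
\end{itemize}
They depend only on the two types. For a common state they hold whenever $F$ gives the true inner products, by Lemma \ref{box}. So their failure probability $\eta=\eta(\sigma,\sigma')$ has mean $O(\varepsilon)$. Fix a pair for which $\eta$ is below a small absolute constant.

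Outside probability $O(\eta)$ over $\beta$, the failure probability $\eta_\beta$ over $\beta'$ is also below a small absolute constant. Fix such a $\beta$. For a slot $\omega$ of kind (i), Lemma \ref{blr} and (a) give
\[
F(\omega,d')=\ip{\xi(\omega)}{d'}\quad(d'=x_0,x,z),\qquad F(\omega,y)=\ip{\xi^*(\omega)}y
\]
outside probability $O(\eta_\beta+\Gamma^{-1})$. By (a) in the left argument and Lemma \ref{vor}(3), we have $\xi(u+u')=\xi(u)+\xi(u')$ and $\xi(u+d)=\xi(u)+\xi(d)$ for $d=x_0,x,z$. Now let $\beta$ vary and apply Lemma \ref{blr} again. We get a linear map $\Phi$ with $\xi(d)=\Phi d$ for these slots, outside probability $O(\eta+\Gamma^{-1})$. This proves the last two formulas. The symmetry of $F$ and Lemma \ref{vor}(3) give the adjoint relation.

We claim that $\xi(x_0)=\xi^*(x_0)$ for $\beta$ as above. Write $\xi,\xi^*$ for these vectors. The function $F$ takes integer values on pairs from $L$ and $L^*$, so $\xi^*\in L$. By (c) and Lemmas \ref{vor}(4) and \ref{box}, we have $\xi^*\in\gamma pK$.

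For at least $3/4$ of the $S\in\mathcal S$, the failure probability given $S$ is at most $4\eta_\beta$. For such $S$, consider the integer-valued function
\[
d\longmapsto F(x_0,\psi_S(d))-\ip{\xi^*}{\psi_S(d)} .
\]
Since $v$ is independent of $c_i$, we have $F(x_0,v+c_i)-F(x_0,v)=\ip{\xi^*}{c_i}$ outside probability $2\eta_\beta+\Gamma^{-1}$. By (a), our function is thus additive on $(u,u')$ and on $(u,x)$ with probability close to $1$. By Lemma \ref{blr}, it agrees at $x$, with probability close to $1$, with a homomorphism $\chi_S:L\to\Z$. By (c),
\[
|S\ip{\xi-\xi^*}x-\chi_S(x)|\le\gamma p
\]
with probability at least $2/3$. Lemma \ref{vor}(4) shows that $S\ip{\xi-\xi^*}b$ is within $1/10$ of an integer for each $b$ in a short basis. But $\ip\xi b$ is a difference of two values of $F$, and $\xi^*,b\in L^\circ$. So \eqref{mult} forces $\ip{\xi-\xi^*}b=0$, proving the claim.

Thus $\Phi x_0\in L\cap\gamma pK$ with probability close to $1$. Lemma \ref{vor}(3), applied to the induced map $L\to V/L$, gives $\Phi L\subset L$. Lemma \ref{vor}(4) gives $\Phi K\subset\gamma K$. Finally, (b) gives $\ip{\Phi x_0}{d'}=\ip{x_0}d$ for corresponding seed vectors, so $\Phi^td'=d$. Exchanging the states completes the proof.
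\end{proof}

We put $\Phi_{\sigma\sigma'}=0$ for the other pairs. By Lemma \ref{box}, applied to a map and its adjoint, each $\Phi_{\sigma\sigma'}$ and each product of two of them has entries satisfying
\begin{equation}\label{band}
|\Phi_{ij}|\le\gamma\min(\lambda_i/\lambda_j,\lambda_j/\lambda_i).
\end{equation}

\subsection{Ranks}

Given \emph{reference states} $\sigma_1,\dots,\sigma_R$, put
\[
\Theta_\sigma=(\Phi_{\sigma\sigma_i})_{i\le R}:V\to V^R,\qquad \Xi(\tau)=(\xi_{\sigma_i}(\tau))_{i\le R}.
\]

\begin{lem}\label{rank1}
Let $R,R'\le n^{0.1}$ and $2\le Q\le n^{0.01}$, and put $w=\lceil hQ\rceil$. For random references and random states $\sigma'_1,\dots,\sigma'_{R'}$, with probability $1-O(1/Q)$,
\[
\dim\sum_j\im\Theta_{\sigma'_j}\le\rk\Theta_{\sigma_1'}+w .
\]
\end{lem}

\begin{proof}
In the Korkine--Zolotarev basis, the maps $\Phi$ have integer entries of size at most $e^{Cn}$. So a nonzero minor of either matrix in question has $O(n^{2.1})$ prime factors. For a uniform prime $\ell\le n^4$, both ranks are unchanged modulo $\ell$ outside probability $1/n$. It suffices to prove the assertion modulo each such $\ell$.

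Let $U_\sigma$ be the image of $\Theta_\sigma L$ in $(L/\ell L)^R$. Let $Y$ be the reduction of $\Xi(\tau_\sigma(x))$, taken to be $0$ if this vector is not in $L^R$. Put $\eta=n^{-0.4}$. By Proposition \ref{Phi} and Lemma \ref{vor}(2), for all references outside probability $O(1/Q)$, the pair $(\sigma,Y)$ is within $\eta$ of a pair in which $Y$ is uniform on $U_\sigma$. Fix such references, and let $\nu$ be the law of $Y$.

For two samples with a common state, the laws of $(Y,Y')$ and $(Y,Y+Y')$ are within $O(\eta)$ of each other. The first is within $\sqrt\varepsilon$ of $\nu\otimes\nu$. So the distance $\Delta(y)$ between $\nu$ and its translate by $y$ has $\nu$-mean $O(\eta)$.

The set $\{\Delta\le\sqrt\eta\}$ has mass $1-O(\sqrt\eta)$. If $\Delta(y)\le1/2$, this set meets its translate by $y$, so $\Delta(y)\le2\sqrt\eta$. Hence $U=\{\Delta\le1/2\}$ is a subgroup, and $\nu$ is within $O(\sqrt\eta)$ of the uniform law on $U$. It follows that $U_\sigma\subset U$ outside probability $O(\sqrt\eta)$.

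Consider the event that $U_\sigma$ is a subspace of $U$ of codimension greater than $w$, that $Y\in U_\sigma$, and that $\nu(Y)\le2/\#U$. For independent $\sigma$ and $Y$, its probability is at most $2^{-w}$. By \eqref{KL} and Lemma \ref{plateau}(1), its actual probability is $O(h/w)$. The two conditions on $Y$ fail with probability $O(\sqrt\eta)$. So the codimension is at most $w$ outside probability $O(1/Q)$. Since $R'\sqrt\eta\le1/Q$, the lemma follows.
\end{proof}

\begin{lem}\label{rank2}
Let $Q,w$ be as above. For some $R=O(wQ)$, there is an operator $B$ on $V^R$, depending only on the references, such that $\Theta_\sigma^tB\Theta_\sigma=1$ with probability $1-O(1/Q)$. Moreover, $\rk(\Phi_{\sigma\sigma'}^t\Phi_{\sigma\sigma'}-1)\le w$ with probability $1-O(1/Q)$.
\end{lem}

\begin{proof}
Take two sequences of states, and put $B_m=(\Phi_{\sigma_j'\sigma_i})_{i,j\le m}$. By Lemma \ref{rank1} and its transpose, $\rk B_m\le\rk B_1+2w$ for $m=\lceil wQ\rceil+1$, outside probability $O(1/Q)$. So there is a fixed $m\le\lceil wQ\rceil$ with $\rk B_{m+1}=\rk B_m$ outside probability $O(1/Q)$. With the same probability, $\rk B_m\le n+w$.

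Let $X_\sigma,X'_\sigma$ and $\Xi,\Xi'$ be the maps $\Theta_\sigma$ and $\Xi$ for the first $m$ terms of the two sequences. Let $B_m^+$ be the pseudoinverse. Equality of the ranks says that, for two further states,
\begin{equation}\label{schur}
\im X_\sigma\subset\im B_m,\qquad\Phi_{\sigma\sigma'}=(X'_{\sigma'})^tB_m^+X_\sigma .
\end{equation}
Hence the types $\tau,\tau'$ of the $x$-slots of two blocks satisfy
\[
F(\tau,\tau')=\ip{B_m^+\Xi(\tau)}{\Xi'(\tau')}
\]
outside probability $O(1/Q)$, if the states are independent. By Lemma \ref{plateau}(2), this also holds for a common state. There it reads $\ip x{x'}=\ip{B_m^+X_\sigma x}{X'_\sigma x'}$. By Lemma \ref{vor}(3), we get $(X_\sigma')^tB_m^+X_\sigma=1$ outside probability $O(1/Q)$. Taking all $R=2m$ references proves the first assertion.

The operator $\pi=X_{\sigma'}(X'_{\sigma'})^tB_m^+$ is then an idempotent of rank $n$ on $\im B_m$. So $1-\pi$ has rank at most $w$ there. By \eqref{schur} in both orders, $\Phi_{\sigma'\sigma}\Phi_{\sigma\sigma'}=(X_\sigma')^tB_m^+\pi X_\sigma$. This proves the second assertion.
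\end{proof}

Fix $R$ from Lemma \ref{rank2} with $Q=n^\delta$, and put $A_\sigma=\Theta_\sigma\Theta_\sigma^t$, an $R\times R$ matrix over $\cO$. Let $\sigma^\flat$ be one more state. For a suitable $w=n^{O(\delta)}$, with probability $1-o(1)$,
\begin{equation}\label{ranks}
\Theta_\sigma\text{ is injective},\qquad\rk(\Phi_{\sigma\sigma_i}^t\Phi_{\sigma\sigma_i}-1)\le w\ \ (i\le R),\qquad\rk(A_\sigma-A_{\sigma^\flat})\le2w .
\end{equation}
For the second statement, use Lemma \ref{rank2} again with $Q=Rn^\delta$. For the third, Lemma \ref{rank1} shows that the images of $\Theta_\sigma$ and $\Theta_{\sigma^\flat}$ meet in dimension at least $n-w$. If $\Theta_\sigma x=\Theta_{\sigma^\flat}x'$, then $|x|=|x'|$ by Lemma \ref{rank2}. So $\Theta_\sigma-\Theta_{\sigma^\flat}\phi$ has rank at most $w$ for some $\phi\in O(V)$.

\subsection{Heavy windows}

Let $\Pi$ denote the coordinate projection of a window, acting on $V$ or diagonally on $V^R$.

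\begin{prop}\label{heavy}
With probability $1-o(1)$, every heavy window satisfies
\[
\|\Pi(A_\sigma-A_{\sigma^\flat})\Pi\|_2^2\le2n^{0.85}.
\]
\end{prop}

\begin{proof}
Take two groups of $j_0$ blocks. By Lemma \ref{plateau}(2), the law of their types changes by at most $3j_0\sqrt\varepsilon=n^{-0.01+O(\delta)}$ if a common state is replaced by one independent state for each group. Put $j=\lceil n^{0.48}\rceil$. Outside probability $e^{-n^{0.4}}$, each width in $\Sigma$ occurs at least $2j$ times in each group.

For a heavy window $I_\alpha$, use the first $2j$ blocks of width $s=\Gamma^{\alpha-3}$ in each group. By Lemma \ref{gauss}, we may replace their vectors $z/(Ps)$ by independent copies of $G$. This changes the quantities below by $o(1)$. The formulas of Lemma \ref{plateau}(3) and Proposition \ref{Phi} hold for all the slots used, outside probability $O(j_0^2\varepsilon)$. Let $\pi_W$ be the projection onto the subspace of Lemma \ref{gauss}. By \eqref{band},
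\begin{equation}\label{leak}
\Pi\pi_W=\Pi,\qquad\|\Pi\Phi(1-\pi_W)\|\le\Gamma^{-1/2}.
\end{equation}

\emph{Operator norms.} Form the $j\times j$ matrix of values $F(z,z')/(Ps)^2$ between the groups. Let $\mathbf G,\mathbf G'$ be independent $n\times j$ matrices whose columns are independent copies of $G$. For a common state, our matrix is $\mathbf G'^t\mathbf G$. Its norm is at most $C\sqrt{nj}$ outside probability $2e^{-j}$: first bound $\|\mathbf G'\|$, and then condition on $\mathbf G'$. So the same bound holds for independent states and all heavy windows, outside probability $n^{-0.01+O(\delta)}$. In that case the matrix is $\mathbf G'^t\Phi\mathbf G$.

Choose unit vectors $b,b'\in W$ with $\ip{\Phi b}{b'}=\theta:=\|\pi_W\Phi\pi_W\|$. Reflecting $\mathbf G$ in $b^\perp$, or $\mathbf G'$ in $b'^\perp$, preserves the law. The alternating sum of the four resulting matrices has norm $4\theta|\mathbf G^tb||\mathbf G'^tb'|$, which is at least $2\theta j$ with probability $1-o(1)$. So $\|\mathbf G'^t\Phi\mathbf G\|\ge\theta j/2$ with conditional probability at least $1/5$. By \eqref{leak}, we conclude that $\|\Pi\Phi\|\le Cn^{0.26}$ for all heavy windows, outside probability $n^{-0.01+O(\delta)}$.

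This holds for all $\Phi_{\sigma\sigma_i}$ with probability $1-o(1)$. By \eqref{ranks}, each $\Pi\Phi_{\sigma\sigma_i}$ has at most $w$ singular values above $1$. Hence
\begin{equation}\label{crude}
\|\Pi A_\sigma\Pi\|_2=\|\Theta_\sigma^t\Pi\Theta_\sigma\|_2\le R(n+Cwn^{1.04})^{1/2}\le n^{0.52+O(\delta)},
\end{equation}
and likewise for $\sigma^\flat$.

\emph{Covariances.} Let $\zeta_l,\zeta_l'$ ($l\le j$) be the vectors $\Pi\,\Xi(\tau(z))/(Ps)$ of the first group, and let $\tilde\zeta_l,\tilde\zeta_l'$ be those of the second. The statistic
\[
Z=\frac1j\sum_{l\le j}\Bigl(\ip{\zeta_l}{\zeta_l'}^2-2\ip{\zeta_l}{\tilde\zeta_l}^2+\ip{\tilde\zeta_l}{\tilde\zeta_l'}^2\Bigr)
\]
depends only on the types and the references. Fix states $\sigma,\sigma^\flat$ for the two groups, possibly equal, that satisfy \eqref{crude}. The vectors are then copies of $\Pi\Theta_\sigma G$ and $\Pi\Theta_{\sigma^\flat}G$. By \eqref{leak}, the mean of $Z$ is $\|\Pi(A_\sigma-A_{\sigma^\flat})\Pi\|_2^2+o(1)$. For matrices $X,X'$ and independent subgaussian $G,G'$,
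\[
\E\ip{XG}{X'G'}^4\le C\|X^tX'\|_2^4\le C\|XX^t\|_2^2\,\|X'X'^t\|_2^2 .
\]
So the variance of $Z$ is at most $n^{2.08+O(\delta)}/j\le n^{1.6+O(\delta)}$. By Chebyshev's inequality, with probability $1-o(1)$,
\[
\bigl|Z-\|\Pi(A_\sigma-A_{\sigma^\flat})\Pi\|_2^2\bigr|\le n^{0.85}
\]
for all of the at most $2n^{0.005}$ heavy windows. For a common state, this gives $|Z|\le n^{0.85}$. That bound passes to independent states, and the proposition follows.
\end{proof}

\subsection{Counting the states}

Fix the references and $\sigma^\flat$. Let $\cL$ be the set of states $\sigma$ for which all $\Phi_{\sigma\sigma_i}$ are as in Proposition \ref{Phi}, and for which \eqref{ranks} and the conclusion of Proposition \ref{heavy} hold. We can make the choices so that $\cL$ has probability $1-o(1)$. It remains to bound $\#\cL$.

\begin{lem}
The matrix $A_\sigma$ takes at most $\exp(n^{0.995+O(\delta)})$ values on $\cL$.
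\end{lem}

\begin{proof}
Put $\Delta=A_\sigma-A_{\sigma^\flat}$. By \eqref{band}, an entry whose two coordinate indices lie in no common window is at most $\gamma/\Gamma$. Call a window \emph{active} if $\Pi\Delta\Pi$ has an entry of absolute value at least $n^{-2}$. Choose one such entry from each active $I_\alpha$ with $\alpha$ in a fixed class modulo $3$. These entries are the diagonal of a diagonally dominant submatrix. Since $\rk\Delta\le2w$, there are at most $6w$ active windows.

For an active window that is not heavy, $\Pi\Delta\Pi$ has size at most $Rn^{0.995}$, rank at most $2w$, and entries at most $\gamma$. By rounding a singular value decomposition, we can divide these matrices into $\exp(n^{0.995+O(\delta)})$ cells of Hilbert--Schmidt diameter at most $1/n$. Record the active windows and these cells. There are at most $\exp(n^{0.995+O(\delta)})$ records.

If $\sigma,\sigma'\in\cL$ have the same record, then $\|A_\sigma-A_{\sigma'}\|_2^2\le n^{0.86}$. Indeed, the heavy windows contribute $O(n^{0.855})$, and all other entries contribute $O(1)$. By Lemma \ref{count}, a record allows at most $\exp(Cn^{0.86}\log n)$ matrices.
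\end{proof}

\begin{lem}
At most $\exp(n^{O(\delta)})$ states in $\cL$ have a given matrix $A$.
\end{lem}

\begin{proof}
First, $A_\sigma$ and the lattice $\Theta_\sigma L$ determine $\sigma$. Indeed, if they agree for $\sigma$ and $\sigma'$, injectivity gives $\Theta_\sigma=\Theta_{\sigma'}\phi$ with $\phi\in\Aut L$. Each of the two maps takes its seed vectors to those of the references. So $\phi$ takes $\sigma$ to $\sigma'$, and $\sigma=\sigma'$.

Write $\Theta=\Theta_\sigma$. We have
\[
AL^R\subset\Theta L\subset L^R\cap\im A .
\]
The two indices are the orders of $\Lambda/\Theta^t\Lambda^R$ for $\Lambda=L$ and $\Lambda=L^*$ respectively. A group of order $m$ has at most $\exp(C\log^2m)$ subgroups. So it suffices to bound these orders by $\exp(n^{O(\delta)})$.

Put $E=\Phi_{\sigma\sigma_1}^t\Phi_{\sigma\sigma_1}-1$, and let $\pi$ be the orthogonal projection onto $\im E$. The lattice $\Theta^t\Lambda^R$ contains $(1+E)\Lambda$. Hence it contains $\Lambda\cap\ker E$, and the quotient is generated by $E\Lambda$, thus by $w$ elements.

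Let $m_1$ be the determinant of $E$ on $\im E$. It is a nonzero integer with $|m_1|\le\gamma^w$, and $m_1\pi\in\Z[E]$. It follows that $\Theta^t\Lambda^R$ contains $m_1\pi\Theta^t\Theta\Lambda$. The determinant $m_2$ of $m_1\pi\Theta^t\Theta$ on $\Lambda\cap\im E$ is nonzero, because $\Theta$ is injective, and $|m_2|\le\gamma^{w^2+w}$. Since $m_1\Lambda\subset(\Lambda\cap\im E)+(\Lambda\cap\ker E)$, the quotient is killed by $m_1m_2$. Its order is at most $|m_1m_2|^w\le\exp(n^{O(\delta)})$.
\end{proof}

The two lemmas give $\#\cL\le\exp(n^{0.995+O(\delta)})$. For the values of $\cD_\kappa$ excluded in Lemma \ref{plateau}, take the empty list. This proves Proposition \ref{list}, and with it Theorem \ref{main}.

\end{document}
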